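\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\pp}{\mathbf p}
\newcommand{\ee}{\mathbf e}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\La}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Thresholds for traces of circular ensembles]{Total variation thresholds for the traces of circular $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many traces of powers of a circular $\beta$-ensemble of size $n$ are jointly close, in total variation, to their Gaussian limits. For a Haar unitary matrix the distance jumps from $0$ to $1$ when the number of traces crosses $n\log\log n/\log n$. For every other $\beta>0$ the transition takes place at the scale $n^{2/3}$, and we compute its profile. The main tool is a flow on the eigenvalues which translates the vector of traces exactly and depends holomorphically on the translation.
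\end{abstract}
\maketitle

\section{Introduction.}

For $\beta>0$, the circular $\beta$-ensemble is the probability measure
\begin{equation}\label{model}
\PP(d\theta):=\frac1{Z_{n,\beta}}\prod_{j<l}|z_j-z_l|^\beta\,d\theta_1\dots d\theta_n,\qquad z_j:=e^{i\theta_j},
\end{equation}
on $(\mathbb R/2\pi\mathbb Z)^n$. Set $\alpha:=2/\beta$ and $p_k:=\sum_jz_j^k$ for $k\in\mathbb Z$. When $\beta=2$, the $z_j$ are the eigenvalues of a Haar unitary matrix $U$ and $p_k=\operatorname{Tr}U^k$. Let $\nu_m$ be the law of $\pp:=(p_1,\dots,p_m)$. Let $\gamma_m$ be the law of independent rotation-invariant complex Gaussians $g_1,\dots,g_m$ with $\E|g_k|^2=\alpha k$. For fixed $m$, $\nu_m$ converges to $\gamma_m$ as $n\to\infty$ \cite{J88,DS}. The total variation distance
$$d_\beta(n,m):=\|\nu_m-\gamma_m\|_{TV}=\sup_B|\nu_m(B)-\gamma_m(B)|$$
is nondecreasing in $m$. It equals $1$ when $2m>n$, because $\nu_m$ is then singular. In this paper we locate the transition from $0$ to $1$ for every $\beta$.

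The unitary case has been studied the most. Diaconis and Shahshahani \cite{DS} found that the mixed moments of low weight are exactly Gaussian, see also \cite{DE}. Answering a conjecture of Diaconis, Johansson \cite{J97} proved a super-exponential bound in total variation for a fixed linear combination of traces. D\"obler and Stolz \cite{DoS} allowed $m$ to grow, in Wasserstein distance. The strongest results we know are due to Johansson and Lambert \cite{JL}. They prove a fast rate in total variation for $m\ll\sqrt n$, up to logarithms, and a Gaussian approximation without a fast rate for $m\ll n^{2/3}$. See \cite{CJ} for the other classical groups and \cite{CJL} for a single high power.

For general $\beta$, Jiang and Matsumoto \cite{JM} estimated the mixed moments, and Webb \cite{We} obtained a Wasserstein approximation for $m=o(n^{2/7})$. On the real line, rates for fixed test functions are given in \cite{LLW,AHMP}. As far as we know, the optimal range of $m$ had not been found for any $\beta$.
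\\

Our first result concerns Haar unitary matrices. Put
$$m_*:=\frac{n\log\log n}{\log n}.$$

\begin{thm}\label{thm:U}
Let $\beta=2$ and fix $A>0$.
\begin{enumerate}
\item If $A>1$ and $m\le m_*/A$, then $d_2(n,m)\le n^{-(A-1)/2+o(1)}$.
\item If $A<1$ and $m\ge m_*/A$, then $d_2(n,m)\to1$. Moreover, there are measurable functions $\Theta_n:\C^m\to\C$ such that $\Theta_n(\pp)-\det U\to0$ in probability.
\end{enumerate}
\end{thm}

In particular, $d_2(n,m)$ decays faster than any power of $n$ whenever $m=o(m_*)$. So nothing happens at the scale $n^{2/3}$ when $\beta=2$. For all other values of $\beta$ it is the exact scale of the transition.

\begin{thm}\label{thm:beta}
Let $\beta>0$, and let $\tilde\gamma_m$ be defined as $\gamma_m$, with variances $\alpha k/(1+(\alpha-1)k/n)$.
\begin{enumerate}
\item There is a constant $C_\beta$ such that, for large $n$ and $1\le m\le n^{4/5}$,
$$\|\nu_m-\tilde\gamma_m\|_{TV}\le C_\beta\,\frac{m^{5/2}\sqrt{\log n}}{n^2}.$$
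\item If $\beta\ne2$ and $m/n^{2/3}\to c\in[0,\infty]$, then
$$d_\beta(n,m)\longrightarrow\operatorname{erf}\Bigl(\frac{|1-2/\beta|\,c^{3/2}}{\sqrt{24}}\Bigr),\qquad \operatorname{erf}(x):=\frac2{\sqrt\pi}\int_0^xe^{-t^2}dt.$$
\end{enumerate}
\end{thm}

\begin{rem}
The location of both transitions is sharp. We do not claim that the rates in Theorems \ref{thm:U}(1) and \ref{thm:beta}(1) are optimal, and we do not describe the window $m=(1+o(1))m_*$.
\end{rem}

To prove the upper bounds we show that $\nu_m$ almost satisfies the Gaussian integration by parts formula. When $\beta=2$, we express the error exactly through high Fourier coefficients of the test function along the curve $w\mapsto(w,\dots,w^m)$. These coefficients would be small for an analytic test function, but total variation requires arbitrary bounded ones. The missing analyticity comes from a transport map, which moves the translation off the test function and onto an explicit holomorphic density.

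Changes of variables in log-gases go back to \cite{J88}, and maps of finite size were used in \cite{Sh,BFG}. As in Bekerman, Figalli and Guionnet \cite{BFG}, our map is the flow of a vector field obtained by inverting a linear operator, and its density is controlled by integrating a divergence along the flow. Here the operator depends on the configuration, like the covariance matrix in Malliavin calculus, and this makes the translation exact.

Section \ref{s:flow} constructs the flow. Section \ref{s:stein} reduces the upper bounds to an approximate integration by parts formula. We derive this formula from loop equations in Section \ref{s:loop}, which proves Theorem \ref{thm:beta}, and from the complex flow in Section \ref{s:U}, which proves Theorem \ref{thm:U}(1). Section \ref{s:low} constructs the test that proves Theorem \ref{thm:U}(2).
\\

\textit{Notation.} Throughout, $n$ is large. Constants may depend on $\beta$, $A$ and the auxiliary parameters $\eps,D$, but not on $n$ or $m$. We write $O(n^{-\infty})$ for a quantity that is $O(n^{-D})$ for every $D$. For a function on the circle, $\av f$ is its mean, $\hat f(k):=\av{fe^{-ikt}}$, and convolutions and norms refer to the uniform probability. We set $\partial_k:=\partial/\partial p_k$ and $\partial_{-k}:=\partial/\partial\bar p_k$. The norm $\|G\|_{C^r}$ is the largest supremum of a partial derivative of order at most $r$.

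\section{Translating the traces by a flow}\label{s:flow}

From now on we assume that either $m\le n^{4/5}$, or $\beta=2$ and $m=O(m_*)$. We set $\Lambda:=\sqrt{\log n}\,\log\log n$, so that $\Lambda m/n\to0$.

\subsection{A priori estimates}
Give $p_k$ the weight $k$. The following comparison is the mechanism behind \cite{JM}.

\begin{lem}\label{lem:mom}
Let $Q$ be a polynomial in $p_1,p_2,\dots$ of weight at most $n/2$. Then $\E|Q(p)|^2\le e\,\E|Q(g)|^2$. If $\beta=2$, then $\E|Q(p)|^2\le\E|Q(g)|^2$ with no restriction on the weight.
\end{lem}

\begin{proof}
The Jack functions $P_\lambda$ of parameter $\alpha$ are orthogonal for both inner products. By \cite[Section VI.10]{Mac},
$$\frac{\E|P_\lambda(p)|^2}{\E|P_\lambda(g)|^2}=\prod_{(i,j)\in\lambda}\Bigl(1+\frac{1-\alpha}{n+j\alpha-i}\Bigr)$$
if $\lambda$ has at most $n$ rows, and the ratio is $0$ otherwise. For $|\lambda|\le n/2$ every factor lies in $[0,1+2/n]$. For $\alpha=1$ every factor equals $1$.
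\end{proof}

Applying the lemma to powers of a linear form gives
\begin{equation}\label{mom}
\E\Bigl|\sum_{k=1}^Kc_kp_k\Bigr|^{2q}\le e\,q!\Bigl(\alpha\sum_kk|c_k|^2\Bigr)^q\qquad\text{if $qK\le n/2$ or $\beta=2$.}
\end{equation}
For $\beta=2$ and exponentially decaying $c_k$, polynomial approximation also gives
\begin{equation}\label{szego}
\E\Bigl|\exp\sum_{k\ge1}c_kp_k\Bigr|^2\le\exp\sum_{k\ge1}k|c_k|^2.
\end{equation}
Define the good set
$$\G:=\Bigl\{\theta:\ \Bigl|\sum_{k\ge1}p_k\xi^k\Bigr|\le\Lambda m\ \text{ for all }|\xi|\le e^{-1/m}\Bigr\},$$
and define $\G'\subset\G$ in the same way with $\Lambda/2$ in place of $\Lambda$. The terms with $k>m\log^2n$ contribute $O(n^{-\infty})$, and the series is $Cnm^2$-Lipschitz on the disc. So \eqref{mom}, with $q$ a small multiple of $\Lambda^2$, and a union bound over a net give
\begin{equation}\label{good}
\PP(\G')=1-O(n^{-\infty}).
\end{equation}

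A trigonometric polynomial $\phi$ of degree $K\le Cm$ satisfies the classical inequalities
$$\|\phi'\|_q\le Cm\|\phi\|_q,\qquad\|\phi\|_\infty\le Cm\|\phi\|_1,\qquad\|\phi(\cdot+is)\|_q\le e^{K|s|}\|\phi\|_q.$$
The function $n+2\Re\sum_kp_k\xi^k$ is a sum of Poisson kernels. Hence, on $\G$, an arc of length $1/m$ contains at most $Cn/m$ particles. Bounding $|\phi|$ by its means over discs of radius $1/m$, we obtain
\begin{equation}\label{sample}
\sum_j|\phi(\theta_j+d_j)|\le Cn\|\phi\|_1\qquad\text{for }\theta\in\G,\ d\in\C^n,\ |d|_{\ell^\infty}\le1/m.
\end{equation}

Finally, for a fixed function $\psi$, the divergence of the vector field $(\psi(\theta_j))_j$ with respect to $\PP$ is
$$\La\psi:=\sum_j\psi'(\theta_j)+\frac\beta2\sum_{j<l}\bigl(\psi(\theta_j)-\psi(\theta_l)\bigr)\cot\frac{\theta_j-\theta_l}2.$$
We have $\La1=0$. The identity $(x^k-y^k)\frac{x+y}{x-y}=x^k+y^k+2\sum_{a=1}^{k-1}x^ay^{k-a}$ gives
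\begin{equation}\label{div}
\La e^{ikt}=\frac i\alpha\Bigl[\bigl(n+(\alpha-1)k\bigr)p_k+\sum_{a=1}^{k-1}p_ap_{k-a}\Bigr],\qquad k\ge1,
\end{equation}
and $\La e^{-ikt}$ is the conjugate expression.

\subsection{Constructing the flow}
Fix $\eps\in(0,1/4)$. Let $\mathcal T$ be the space of complex trigonometric polynomials of degree at most $(1+\eps)m$, and set $\|J\|_*:=m\|J\|_1$. Let $V\in\mathcal T$ be a de la Vall\'ee Poussin kernel: $V$ is real and even, $\hat V(k)=1$ for $|k|\le m$, and $\|V\|_1\le C$.

\begin{prop}\label{prop:flow}
There is $c>0$ such that, for $\theta\in\G$ and $J\in\mathcal T$ with $\|J\|_*<c\Lambda$, one can define $T_J\theta\in\C^n$ and $\rho_J(\theta)\in\C$, holomorphic in $J$, with the following properties.
\begin{enumerate}
\item $p_k(T_J\theta)=p_k(\theta)+ik\hat J(-k)$ for $|k|\le m$.
\item $|T_J\theta-\theta|_{\ell^\infty}\le C\|J\|_*/n$, $\ |T_J\theta-\theta|_{\ell^1}\le C\|J\|_*/m$, and $|\log\rho_J|\le C\Lambda\|J\|_*$.
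\item If $J$ is real, then $T_J$ is real, $T_J(\G)\supset\G'$, and for integrable $F$,
$$\E\bigl[1_{T_J(\G)}F\bigr]=\E\bigl[1_\G\,\rho_J\,F\circ T_J\bigr].$$
\end{enumerate}
\end{prop}

\begin{proof}
For a complex configuration $\vartheta$, define an operator on $\mathcal T$ by
$$B_\vartheta\psi:=\frac1n\sum_j\psi(\vartheta_j)V(\cdot-\vartheta_j)-V*\psi.$$
We shall let $T_J$ be the time-one map of
\begin{equation}\label{ode}
\dot\vartheta_j=\psi_\vartheta(\vartheta_j),\qquad\psi_\vartheta:=\frac1n(I+B_\vartheta)^{-1}J.
\end{equation}
Taking Fourier coefficients in $(I+B_\vartheta)\psi_\vartheta=J/n$ gives $\sum_j\psi_\vartheta(\vartheta_j)e^{ik\vartheta_j}=\hat J(-k)$ for $|k|\le m$. So (1) holds as soon as the flow exists.

Fix $\theta\in\G$ and consider the neighborhood
$$\mathcal N:=\{\theta+d:\ d\in\C^n,\ |d|_{\ell^\infty}\le1/m,\ |d|_{\ell^1}\le\Lambda/m\}.$$
Choose $\chi_0\in C_c^\infty(\mathbb R)$, real and equal to $1$ on $[0,4]$, and set
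$$q_\pm(t):=\sum_{k\ge1}\chi_0(k/m)\,p_{\pm k}(\vartheta)\,e^{\mp ikt}.$$
By Poisson summation, the kernel with Fourier coefficients $\chi_0(k/m)e^{k/m}$ is bounded in $L^1$. Therefore $\|q_\pm\|_\infty\le C\Lambda m$ at $\vartheta=\theta$. Since $|\partial_{\vartheta_j}q_\pm|\le Cm^2$, the same bound holds on all of $\mathcal N$.

For $\phi$ of degree at most $4m$ we have $\sum_j\phi(\vartheta_j)=\av{\phi\,(n+q_++q_-)}$. Hence
$$B_\vartheta\psi=\frac1nV*\bigl((q_++q_-)\psi\bigr),$$
and $B_\vartheta$ has norm $O(\Lambda m/n)=o(1)$ for both $\|\cdot\|_1$ and $\|\cdot\|_\infty$. It follows that, on $\mathcal N$,
\begin{equation}\label{psi}
\|\psi_\vartheta\|_\infty\le\frac{C\|J\|_*}n,\qquad\|\psi_\vartheta\|_1\le\frac{C\|J\|_*}{nm}.
\end{equation}
By \eqref{sample}, $|\dot\vartheta|_{\ell^\infty}\le C\|J\|_*/n$ and $|\dot\vartheta|_{\ell^1}\le C\|J\|_*/m$. If $c$ is small, the solution stays in $\mathcal N$ up to time one. It is holomorphic in $J$ and satisfies the first two bounds in (2).

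The divergence of \eqref{ode} with respect to $\PP$ is
\begin{equation}\label{fulldiv}
\La\psi_\vartheta+\sum_j(\partial_{\vartheta_j}\psi_\vartheta)(\vartheta_j).
\end{equation}
By \eqref{div},
$$\La\psi=\frac i\alpha\bigl\langle\psi\,[n(q_+-q_-)+q_+^2-q_-^2]\bigr\rangle+\Bigl(1-\frac1\alpha\Bigr)\av{\psi'(q_++q_-)}.$$
This expression is holomorphic in $\vartheta$, and \eqref{psi} gives $|\La\psi_\vartheta|\le C\Lambda\|J\|_*$. Next, the formula $\partial_{\vartheta_j}\psi_\vartheta=-(I+B_\vartheta)^{-1}(\partial_{\vartheta_j}B_\vartheta)\psi_\vartheta$ gives
$$\|\partial_{\vartheta_j}\psi_\vartheta\|_\infty\le\frac Cn\bigl(m|\psi_\vartheta'(\vartheta_j)|+m^2|\psi_\vartheta(\vartheta_j)|\bigr).$$
By \eqref{sample}, the sum in \eqref{fulldiv} is at most $Cm^2\|\psi_\vartheta\|_1\le C\|J\|_*$ in modulus. We define $\log\rho_J(\theta)$ as the integral of \eqref{fulldiv} along the trajectory. This completes (2).

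If $J$ is real, the flow is real and injective, and distinct particles remain distinct. The identity in (3) is then Liouville's formula. Finally, $T_{-J}$ changes $\sum_kp_k\xi^k$ by at most $Cm^2|T_{-J}\theta-\theta|_{\ell^1}\le\Lambda m/2$ on $|\xi|\le e^{-1/m}$. So $T_{-J}(\G')\subset\G$, and $T_JT_{-J}$ is the identity on $\G'$.
\end{proof}

As a first application, take $y\in\C^m$ with $\Lambda m|y|\le1$ and $J(t):=2\Re\sum_ky_ke^{-ikt}/(ik)$. Then $\|J\|_*\le2m|y|$, so the proposition and \eqref{good} give
\begin{equation}\label{tiny}
|\E f(\pp+y)-\E f(\pp)|\le\bigl(C\Lambda m|y|+O(n^{-\infty})\bigr)\|f\|_\infty.
\end{equation}

\section{Approximate integration by parts}\label{s:stein}

Let $v_k$ be variances with $k/C\le v_k\le Ck$, and set
$$\D_kG:=\bar p_kG-v_k\partial_kG.$$
This has mean zero under the Gaussian law with these variances. We look for a random vector $Y=(Y_1,\dots,Y_m)$, independent of the choice of $G$, such that
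\begin{equation}\label{ibp}
\bigl|\E\,\D_kG(\pp)-\E[G(\pp)Y_k]\bigr|\le n^{-D}\|G\|_{C^6}
\end{equation}
for $1\le k\le m$ and all smooth $G:\C^m\to\C$. The next lemma is a form of Stein's method. We write $|Y|$ for the Euclidean norm.

\begin{lem}\label{lem:stein}
For every $D_0>0$ there is $D$ such that \eqref{ibp} implies, for $0\le m'<m$,
$$\|\nu_m-\nu_{m'}\otimes\gamma\|_{TV}\le\frac{C\,\E|Y|}{\sqrt{m'+1}}+n^{-D_0},$$
where $\gamma$ is the Gaussian law with variances $(v_k)_{m'<k\le m}$.
\end{lem}

\begin{proof}
Let $f:\C^m\to[0,1]$ be measurable. Mollify $f$ at the scale $n^{-D_0-3}$ in each real coordinate. By \eqref{tiny}, this changes its integrals against both measures by $o(n^{-D_0})$. We may therefore assume that $f$ is smooth and $\|f\|_{C^7}\le Cn^{7(D_0+3)}$.

Let $P_t$ be the Ornstein--Uhlenbeck semigroup of $\gamma$, acting on the last $m-m'$ coordinates. On real functions its generator is $-2\Re\sum_{k>m'}\D_k\partial_{-k}$. Thus
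$$\int f\,d\nu_m-\int f\,d(\nu_{m'}\otimes\gamma)=2\Re\int_0^\infty\sum_{k>m'}\E\,\D_k(\partial_{-k}P_tf)\,dt.$$
Mehler's formula gives
$$\sum_{k>m'}v_k|\partial_{-k}P_tf|^2\le\frac{Ce^{-2t}}{1-e^{-2t}},\qquad\|\partial_{-k}P_tf\|_{C^6}\le e^{-t}\|f\|_{C^7}.$$
We conclude by \eqref{ibp} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Loop equations and the scale $n^{2/3}$}\label{s:loop}

\begin{proof}[Proof of Theorem \ref{thm:beta}]
Let $m\le n^{4/5}$. For $l\ne0$ and a smooth function $F$ of finitely many traces, put
$$d_l(F):=\operatorname{sgn}(l)\,\E[p_{-l}F]-\alpha l\,\E[\partial_lF].$$
Suppose that $F$ depends only on the $p_l$ with $|l|\le M$, and let $1\le k\le M$. Integration by parts along the vector field $(e^{-ik\theta_j})_j$ and \eqref{div} give the loop equation
$$\E\Bigl[\Bigl(\bigl(n+(\alpha-1)k\bigr)p_{-k}+\sum_{a=1}^{k-1}p_{-a}p_{a-k}\Bigr)F\Bigr]=\alpha\sum_{l\ne0}l\,\E[p_{l-k}\partial_lF].$$
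The set $I:=\{l:|l|\le2M,\ |l-k|\le2M\}$ contains $[-M,M]$ and is invariant under $l\mapsto k-l$. Pairing $l$ with $k-l$ shows that
$$\sum_{l\in I}\operatorname{sgn}(l)\,p_{-l}p_{l-k}=np_{-k}+\sum_{a=1}^{k-1}p_{-a}p_{a-k}.$$
The loop equation therefore reads
\begin{equation}\label{loop}
n\,d_k(F)=(1-\alpha)k\,\E[p_{-k}F]-\sum_{l\in I\setminus\{0,k\}}d_l(p_{l-k}F).
\end{equation}
By conjugation, \eqref{loop} also holds for $-M\le k\le-1$.

We iterate this identity with $M_j:=2^jm$. Define the vectors and matrices
$$b^{(j)}:=\bigl((1-\alpha)kp_{-k}\bigr)_{0<|k|\le M_j},\qquad
Q_j:=\bigl(p_{l-k}1_{0<|l-k|\le M_{j+1}}\bigr)_{0<|k|\le M_j,\ 0<|l|\le M_{j+1}}.$$
After $r$ steps we get, for $1\le k\le m$,
\begin{equation}\label{iter}
d_k(G)=\sum_{j=0}^{r-1}\frac{(-1)^j}{n^{j+1}}\E\bigl[G\,(Q_0\cdots Q_{j-1}b^{(j)})_k\bigr]+\frac{(-1)^r}{n^r}\sum_ld_l\bigl((Q_0\cdots Q_{r-1})_{kl}\,G\bigr).
\end{equation}
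Since $Q_j$ is a submatrix of a Toeplitz matrix, $\|Q_j\|\le2\sup_t|\sum_{k=1}^{M_{j+1}}p_ke^{ikt}|$. This supremum is comparable to a maximum over $O(M_j)$ points. So \eqref{mom}, with a moment of order $\log n$, gives for fixed $j$ and $q$
$$\bigl(\E\|Q_j\|^q\bigr)^{1/q}\le Cm\sqrt{\log n}.$$
Also $\E|b^{(j)}|^2\le Cm^4$ and $\|\partial_lQ_j\|\le1$. The last term of \eqref{iter} is then at most $Cn^2(m\sqrt{\log n}/n)^r\|G\|_{C^1}$. This is less than $n^{-D-1}\|G\|_{C^1}$ for a fixed large $r$.

Move the term $j=0$ to the left hand side and divide by $1+(\alpha-1)k/n$. We obtain \eqref{ibp} with
$$v_k=\frac{\alpha k}{1+(\alpha-1)k/n},\qquad\E|Y|\le\frac{Cm^3\sqrt{\log n}}{n^2}.$$
Now apply Lemma \ref{lem:stein} with $m'=\lfloor m/2\rfloor$ and $D_0=3$. Repeat with $m'$ in place of $m$, down to $m'=0$. Summing the bounds proves (1).

For (2), suppose first that $c<\infty$. By (1), we may replace $\nu_m$ with $\tilde\gamma_m$. Put $\delta_k:=(\alpha-1)k/n$. Under $\gamma_m$, the variables $E_k:=|g_k|^2/(\alpha k)$ are independent standard exponentials, and
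$$\log\frac{d\tilde\gamma_m}{d\gamma_m}=\sum_{k\le m}\bigl(\log(1+\delta_k)-\delta_kE_k\bigr).$$
We have $\max_k|\delta_k|\to0$ and $\sum_k\delta_k^2\to s^2:=(\alpha-1)^2c^3/3$. So the sum converges in law to a normal variable $X$ with mean $-s^2/2$ and variance $s^2$. The distance therefore tends to $\E(1-e^X)_+=\operatorname{erf}(s/\sqrt8)$. The case $c=\infty$ follows by monotonicity in $m$.
\end{proof}

\section{Complex transport in the unitary case}\label{s:U}

In this section $\beta=2$ and $v_k=k$. The upper bound rests on the following estimate.

\begin{prop}\label{prop:key}
Fix $A,D>0$ and $\eps\in(0,1/4)$, and let $m\sim m_*/A$. Then \eqref{ibp} holds with a vector $Y$ such that
$$|Y|\le n^{1-A(1-\eps)(1/2-\eps)+o(1)}.$$
\end{prop}

\subsection{Finding an exact formula for the error}
Let $\Phi(\xi):=\prod_j(\xi-z_j)$ and $\ee(z):=(z,\dots,z^m)$. For $|z|=|w|=1$ and positive $\tau\ne1$, define
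$$\Gamma(z,w):=G\bigl(\pp+\ee(z)-\ee(w)\bigr),\qquad R^\tau[G](z,w):=\E\Bigl[\frac{\Phi(z)}{\Phi(\tau w)}\,\Gamma(z,w)\Bigr].$$
Let $h_j$ be the complete symmetric polynomials of $z_1,\dots,z_n$. Then
$$\frac1{\Phi(\xi)}=\sum_{j\ge0}h_j\xi^{-n-j}\quad(|\xi|>1),\qquad\frac1{\Phi(\xi)}=\frac1{\Phi(0)}\sum_{j\ge0}\bar h_j\xi^j\quad(|\xi|<1).$$
For fixed $n$, the $h_j$ grow at most polynomially in $j$, uniformly in $\theta$, while $\Gamma$ is smooth. So the coefficient of $z^aw^b$ in $R^\tau[G]$ has limits $R^+_{a,b}[G]$ as $\tau\downarrow1$ and $R^-_{a,b}[G]$ as $\tau\uparrow1$. Along each line $a+b=k$ these coefficients decay rapidly, uniformly for $\tau$ near $1$.

The next lemma combines Heine's orthogonality argument with a cancellation of residues, of the kind used in the discrete loop equations of \cite{BGG}.

\begin{lem}\label{lem:id}
We have $R^\pm_{a,b}=0$ for $1\le a\le n-1$. Moreover, for $1\le k\le m$,
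\begin{equation}\label{id}
\E\,\D_kG=\sum_{b\ge k}b\,R^+_{k-b,b}[G]-\overline{\sum_{b\ge-k}(n+b)\,R^+_{-k-b,b}[\bar G]}.
\end{equation}
\end{lem}

\begin{proof}
Regard $z$ as an additional particle $z_{n+1}$, and let $\Delta_n$ and $\Delta_{n+1}$ be the Vandermonde determinants. Then
$$|\Delta_n|^2\frac{\Phi(z)}{\Phi(\tau w)}\Gamma\,z^{-a}=\frac{\Delta_{n+1}\,\Gamma}{\prod_{j\le n+1}(\tau w-z_j)}\cdot\overline{\Delta_n}\,\bigl(\tau w\,\bar z^{\,a}-\bar z^{\,a-1}\bigr).$$
The first factor on the right is antisymmetric in the $n+1$ particles. The antisymmetrization of $\Delta_nz^j$ vanishes for $0\le j\le n-1$. Integrating over all the particles proves the first assertion.

Next, partial fractions show that $R^+_{a,b}-R^-_{a,b}$ is the coefficient of $z^a$ in
$$\sum_j\E\Bigl[z_j^{-b-1}(z-z_j)\,\Gamma(z,z_j)\prod_{l\ne j}\frac{z-z_l}{z_j-z_l}\Bigr].$$
The value $\Gamma(z,z_j)$ does not depend on $z_j$. Also, $|\Delta_n|^2/\prod_{l\ne j}(z_j-z_l)$ is a polynomial in $\bar z_j$. For $b\ge1$ the integrand thus contains only negative powers of $z_j$, so
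\begin{equation}\label{pm}
R^-_{a,b}=R^+_{a,b}\qquad\text{for }b\ge1.
\end{equation}
In addition, $\overline{R^\tau[G]}=(w/(\tau z))^nR^{1/\tau}[\bar G]$, which gives
\begin{equation}\label{conj}
\overline{R^-_{a,b}[G]}=R^+_{n-a,-n-b}[\bar G].
\end{equation}

Finally, expand $\Phi(z)/\Phi(w)$ in nonnegative powers of $w$, multiply by $\Gamma$, apply $w\partial_w$, and set $z=w$. The result is
$$G\sum_{l\ge1}\bar p_lw^l-\sum_{0<|l|\le m}lw^l\,\partial_lG.$$
Taking the coefficient of $w^k$ gives $\E\,\D_kG=\sum_bb\,R^-_{k-b,b}$. Only the terms with $k-b\le0$ or $k-b\ge n$ survive. We use \eqref{pm} for the former and \eqref{conj} for the latter.
\end{proof}

\subsection{Localizing the formula}
The flow can only realize the translation $\ee(z)-\ee(w)$ when $w$ is close to $z$. The vanishing coefficients in Lemma \ref{lem:id} let us reduce to that case.

Let $\omega(b)$ be either $b$ or $n+b$. Put $n_0:=\lfloor\eps n/(4\log n)\rfloor$, and let $N$ be a sum of $\lceil\log n\rceil$ independent uniform variables on $\{0,\dots,n_0-1\}$. The sequence $\chi(b):=\operatorname{Prob}(b+m+N\ge0)$ equals $1$ for $b\ge-m$ and $0$ for $b<-\eps n$. For $|\xi|>1$, set
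$$\kappa(\xi):=\sum_b\omega(b)\chi(b)\xi^{-b}=\omega(-\xi\partial_\xi)\Bigl[\frac{\xi^{m+1}}{\xi-1}\Bigl(\frac{\xi^{n_0}-1}{n_0(\xi-1)}\Bigr)^{\lceil\log n\rceil}\Bigr].$$
Let $\delta:=(\log n)(\log\log n)/n$. Since $n_0\delta\to\infty$, we have for $1<|\xi|\le2$
\begin{align}
|\kappa(\xi)|&\le C|\xi|^{\eps n}\bigl(n|\xi-1|^{-1}+|\xi-1|^{-2}\bigr),\label{k1}\\
|\kappa(\xi)|&\le|\xi|^{\eps n}\,O(n^{-\infty})\qquad\text{if }\delta\le|\arg\xi|\le\pi.\label{k2}
\end{align}
Define
$$S^\tau(z):=\av{\kappa(\tau w/z)\,R^\tau[G](z,w)}_w,\qquad S(z):=\lim_{\tau\downarrow1}S^\tau(z).$$
By the first assertion of Lemma \ref{lem:id},
\begin{equation}\label{Shat}
\hat S(k)=\sum_b\omega(b)\chi(b)R^+_{k-b,b}=\sum_{b\ge k}\omega(b)R^+_{k-b,b}\qquad\text{for }|k|\le m.
\end{equation}

We need a rate for the limit defining $S$. Write $\kappa(\xi/z)\Phi(z)/\Phi(\xi)=\sum_{j\ge(1-\eps)n}K_j\xi^{-j}$. The orthonormality of Schur polynomials gives $\E|h_j|^2=1$ and $\E|\Phi(z)|^2=n+1$. Hence $\E|K_j|\le Cj^3$. The $j$-th Fourier coefficient $\Gamma_j$ of $\Gamma(z,\cdot)$ is at most $Cn^{12}\|G\|_{C^6}j^{-6}$ in modulus. Since $S^\tau=\sum_j\tau^{-j}\E[K_j\Gamma_j]$, we find
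\begin{equation}\label{abel}
|S-S^\tau|\le C(\tau-1)\,n^{12}\|G\|_{C^6}.
\end{equation}
We now fix $\tau:=1+n^{-D-13}$. The inequality $|\Phi(z)|\le|\Phi(\tau z)|$ and \eqref{szego} give
\begin{equation}\label{L2}
\E\,|\Phi(z)/\Phi(\tau w)|^2\le(1-\tau^{-2})^{-4}\le n^C.
\end{equation}
By \eqref{k2}, the part of $S^\tau$ with $|\arg(w/z)|\ge\delta$ is therefore $O(n^{-\infty})\|G\|_\infty$.

\subsection{Transporting and moving the contour}
Write $z=e^{ix}$ and $w=e^{i\varphi}$. Set
\begin{equation}\label{sigma}
\sigma:=\Bigl(\frac12-\eps\Bigr)\frac{\log\log n}m,\qquad\text{so that}\qquad e^{n\sigma}=n^{A(1/2-\eps)+o(1)}.
\end{equation}
Let $\mathcal R$ be the rectangle $\{|\Re\varphi-x|\le\delta,\ -\sigma\le\Im\varphi\le0\}$, and define
$$J_\varphi(t):=\int_x^\varphi V(t-s)\,ds.$$
This is holomorphic in $\varphi$ and real for real $\varphi$. It satisfies $ik\hat J_\varphi(-k)=w^k-z^k$ for $|k|\le m$. On the $1/m$-neighborhood of $\mathcal R$,
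$$\|J_\varphi\|_*\le Cm(\delta+\sigma)\,e^{(1+\eps)m\sigma}\le\lambda:=(\log n)^{1/2-\eps/2}.$$
So Proposition \ref{prop:flow} applies. As $\Lambda\lambda=o(\log n)$, it gives $|\rho_{J_\varphi}|^{\pm1}\le n^{o(1)}$. For $\theta\in\G$, let $\Phi_\varphi$ be the polynomial $\Phi$ of the configuration $T_{J_\varphi}\theta$, and put
$$H(\varphi):=\kappa(\tau w/z)\,\rho_{J_\varphi}(\theta)\,\frac{\Phi_\varphi(z)}{\Phi_\varphi(\tau w)}.$$
For real $\varphi$ we have $\Gamma(z,w)\circ T_{J_\varphi}=G(\pp)$. Proposition \ref{prop:flow}(3), together with \eqref{good}, \eqref{k1} and \eqref{L2}, yields
\begin{equation}\label{moved}
S^\tau(z)=\E\Bigl[G(\pp)\,1_\G\int_{x-\delta}^{x+\delta}H(\varphi)\,\frac{d\varphi}{2\pi}\Bigr]+O(n^{-\infty})\|G\|_\infty.
\end{equation}
The test function no longer depends on $\varphi$, so we can deform the segment to the three other sides of $\mathcal R$.

We first check that $H$ has no pole in $\mathcal R$. Let $\varphi=\varphi_0-it\in\mathcal R$ with $\varphi_0$ real. Cauchy's estimate and Proposition \ref{prop:flow}(2) give
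$$|T_{J_\varphi}\theta-T_{J_{\varphi_0}}\theta|_{\ell^\infty}\le Ct\lambda m/n=o(1)\,t,\qquad|T_{J_\varphi}\theta-T_{J_{\varphi_0}}\theta|_{\ell^1}\le Ct\lambda.$$
The roots of $\Phi_{\varphi_0}$ lie on the unit circle, at distance more than $t$ from $\tau w$. Comparing the products factor by factor gives
\begin{equation}\label{den}
|\Phi_\varphi(\tau w)|\ge e^{-C\lambda}|\Phi_{\varphi_0}(\tau w)|>0.
\end{equation}
For the numerator, note that $|e^{1/m}z-z_j|\ge\max(|z-z_j|,1/m)$. The $\ell^1$ bound in Proposition \ref{prop:flow}(2) then gives
\begin{equation}\label{num}
|\Phi_\varphi(z)|\le e^{C\lambda}|\Phi(e^{1/m}z)|.
\end{equation}

On the vertical sides $|w|^{\eps n}\le n^C$, so $\kappa=O(n^{-\infty})$ by \eqref{k2}. We also have $\E|\Phi(e^{1/m}z)|^2\le(n+1)e^{2n/m}\le n^C$. The real change of variables $T_{J_{\varphi_0}}$ gives
$$\E\bigl[1_\G|\Phi_{\varphi_0}(\tau w)|^{-2}\bigr]\le n^{o(1)}\,\E|\Phi(\tau w)|^{-2}\le\frac{n^{o(1)}}{1-\tau^{-2}}\le n^C.$$
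By \eqref{den}, \eqref{num} and the Cauchy--Schwarz inequality, the vertical sides contribute $O(n^{-\infty})\|G\|_\infty$ to \eqref{moved}.

On the bottom side, $\tau w$ is at distance more than $1/m$ from the circle, so $|\Phi_\varphi(\tau w)|\ge e^{-C\lambda}|\Phi(\tau w)|$. On $\G$,
$$\bigl|\xi\partial_\xi\log(\xi^{-n}\Phi(\xi))\bigr|=\Bigl|\sum_{k\ge1}p_k\xi^{-k}\Bigr|\le\Lambda m\qquad\text{for }|\xi|\ge e^{1/m}.$$
Integrating from $e^{1/m}z$ to $\tau w$ and using \eqref{num}, we get
$$\Bigl|\frac{\Phi_\varphi(z)}{\Phi_\varphi(\tau w)}\Bigr|\le\exp\Bigl(-n\sigma+\frac nm+C\lambda+C\Lambda m(\delta+\sigma)\Bigr)=e^{-n\sigma}n^{o(1)}.$$
On this side \eqref{k1} gives $|\kappa|\le Cnm\,e^{\eps n\sigma}$, and the length is $2\delta$. Hence
$$\mathcal Y(x):=1_\G\int_{x-\delta-i\sigma}^{x+\delta-i\sigma}H(\varphi)\,\frac{d\varphi}{2\pi}\qquad\text{satisfies}\qquad\sup_x|\mathcal Y(x)|\le n^{1+o(1)}e^{-(1-\eps)n\sigma}.$$

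\subsection{Conclusion of the upper bound}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\mathcal Y_1$ and $\mathcal Y_2$ correspond to $\omega(b)=b$ and $\omega(b)=n+b$. They do not depend on $G$. By \eqref{id}, \eqref{Shat}, \eqref{abel} and the previous subsection, \eqref{ibp} holds with
$$Y_k:=\hat{\mathcal Y}_1(k)-\overline{\hat{\mathcal Y}_2(-k)}.$$
Bessel's inequality and \eqref{sigma} give the bound on $|Y|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:U}(1)]
By monotonicity we may take $m=\lfloor m_*/A\rfloor$. Let $m_1:=\lfloor m/2\rfloor$. Apply Proposition \ref{prop:key} and Lemma \ref{lem:stein} to the pair $(m,m_1)$. Then apply them to the pair $(m_1,0)$, with $2A$ in place of $A$. Writing $A_\eps:=A(1-\eps)(1-2\eps)$, we obtain
$$d_2(n,m)\le n^{(1-A_\eps)/2+o(1)}+n^{1-A_\eps+o(1)}+2n^{-D_0}.$$
The result follows because $\eps$ and $D_0$ are arbitrary and $A>1$.
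\end{proof}

\section{Detecting the determinant}\label{s:low}

We now prove Theorem \ref{thm:U}(2). Let $\beta=2$ and $A\in(0,1)$. By monotonicity we may take $m=\lceil m_*/A\rceil$. Fix a small $\eps>0$ and let $\sigma$ be as in \eqref{sigma}. In exponents, $O(\eps)$ is bounded by an absolute constant times $\eps$.

\subsection{Defining the statistic}
Set
$$L:=\lceil40/\eps\rceil,\qquad r:=1-\frac{\log^2n}m,\qquad d:=\Bigl\lceil\frac{(1+\eps)n}m\Bigr\rceil,\qquad m_0:=\Bigl\lfloor\frac{\eps m}{4L}\Bigr\rfloor.$$
Choose an integer $a_0$ with $|a_0+L(m_0-1)/2-n/d|\le1$, and define
$$y(z):=\frac{(1-r)(1+z)}{1-rz},\qquad u(z):=z^{a_0}\Bigl(\frac{1+z+\dots+z^{m_0-1}}{m_0}\Bigr)^L,\qquad\eta:=u+\sum_{j=1}^L\frac{y^j}j.$$
The polynomial $u$ has degree at most $m$ and vanishes at $0$. Both $u$ and $y$ have nonnegative Taylor coefficients. The M\"obius map $y$ is bounded by an absolute constant on the disc $|z|\le1+(1-r)/2$. Put
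$$f(z):=\frac{e^{-\eta(z)}}{1-y(z)},\qquad W(t):=e^{n\eta(0)}\prod_jf(z_je^{-it}),\qquad F:=\av W.$$

The function $W$ is almost local. Indeed, let $\ell:=n^{\eps-1}$. For $\ell\le|t|\le\pi$ we have $|y(e^{it})|\le n^{-\eps/2}$ and $|u(e^{it})|\le n^{-\eps L/2}$. Hence
\begin{equation}\label{local}
f(e^{it})=1+O(n^{-20})\qquad\text{for }\ell\le|t|\le\pi.
\end{equation}

It can also be written in terms of traces. We have $1-y=(r-z)/(1-rz)$. With $c(z)=\sum_{k\ge1}c_kz^k:=\log(1-rz)-\eta(z)+\eta(0)$, this gives
\begin{equation}\label{W}
W(t)=(-1)^n\,\overline{\det U}\,e^{int}\exp\sum_{k\ge1}\Bigl(c_kp_ke^{-ikt}+\frac{r^k}k\bar p_ke^{ikt}\Bigr).
\end{equation}
Our test statistic is
$$Z(\pp):=\Bigl\langle e^{int}\exp\sum_{k=1}^m\Bigl(c_kp_ke^{-ikt}+\frac{r^k}k\bar p_ke^{ikt}\Bigr)\Bigr\rangle_t.$$

For $0\le s\le\sigma$, let $a_k:=c_ke^{ks}$ and $b_k:=r^ke^{-ks}/k$. These numbers are real, and we claim that
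\begin{equation}\label{ab}
\sum_kk(a_k+b_k)^2\le Ce^{2ms}=o(\log n).
\end{equation}
Indeed, $a_k+b_k=-2r^k\sinh(ks)/k-\eta_ke^{ks}$, where $\eta_k$ are the Taylor coefficients of $\eta$. The first part contributes $O(1)$, because $\sigma=o(1-r)$. Each $y^j$ contributes a multiple of its Dirichlet integral over $|z|<e^s$, which is $O(1)$ because $y$ is bounded and injective there. The coefficients of $u$ sum to $1$ and are at most $1/m_0$, so $u$ contributes $O((m/m_0)e^{2ms})$.

By \eqref{szego} and \eqref{ab}, for each fixed $q$,
\begin{equation}\label{Wq}
\|W(t+is)\|_{L^q(\PP)}\le e^{-ns}n^{o(1)}\qquad\text{for }0\le s\le\sigma.
\end{equation}
By Cauchy's estimate, the terms with $k>m$ in \eqref{W} sum to $O(n^{-\infty})$ for real $t$. Therefore
\begin{equation}\label{FZ}
\bigl\|F-(-1)^n\,\overline{\det U}\,Z(\pp)\bigr\|_{L^2(\PP)}=O(n^{-\infty}).
\end{equation}

\subsection{Computing the mean}
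Let $\mathsf s_\lambda,\mathsf h_j,\mathsf e_j$ be the Schur, complete and elementary symmetric functions in the specialization $\sum_j\mathsf h_jz^j=e^{c(z)}$. We use three identities from \cite[Sections I.3--I.4]{Mac}:
\begin{gather*}
\prod_je^{c(z_j)}=\sum_\lambda\mathsf s_\lambda\,s_\lambda(U),\qquad\det U\cdot h_j(U)=s_{(j+1,1^{n-1})}(U),\\
\mathsf s_{(j+1,1^{n-1})}=\sum_{l=0}^j(-1)^l\,\mathsf e_{n+l}\,\mathsf h_{j-l}.
\end{gather*}
Rotation invariance and the orthonormality of the $s_\lambda(U)$ give
$$\E F=\E W(0)=(-1)^n\sum_{j\ge0}r^j\,\mathsf s_{(j+1,1^{n-1})}=e^{c(r)}\sum_{l\ge0}r^l\,[z^{n+l}]e^{-c(z)}.$$
Since $y(r)=1$, we have $e^{c(r)}\ge(1-r^2)/C$. The series $e^{-c}=e^{\eta-\eta(0)}/(1-rz)$ dominates $u^d/(d!\,(1-rz))$ coefficient by coefficient.

Now $u^d$ is the generating function of a symmetric unimodal random variable $N'$ with values in $[0,3n]$, whose center is within $d$ of $n$. Moreover,
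$$\sum_{l\ge0}r^l\,[z^{n+l}]\frac{z^{N'}}{1-rz}=\frac{r^{|N'-n|}}{1-r^2}.$$
By unimodality, the event $|N'-n|\le1/(1-r)$ has probability at least $1/(Cn(1-r))=n^{-o(1)}$. We conclude that
\begin{equation}\label{mean}
\E F\ge\frac{\E\,r^{|N'-n|}}{C\,d!}\ge n^{-(1+\eps)A-o(1)}.
\end{equation}

\subsection{Controlling the fluctuations}
Let $K$ be the multiple of $|1+e^{it}+\dots+e^{i(m_0-1)t}|^{2L}$ with $\av K=1$. It has degree at most $m$, and $K(t)=O(n^{-20})$ for $\ell\le|t|\le\pi$. Set $\zeta:=K*W$, so that $F=\av\zeta$. Shifting the contour of the convolution by $i\sigma$ and using \eqref{Wq}, we get for each fixed $q$
$$\|\zeta(t)\|_{L^q(\PP)}\le e^{m\sigma}e^{-n\sigma}n^{o(1)}=e^{-n\sigma}n^{o(1)}.$$

We modify $\zeta$ in three steps. First restrict $K$ to $[-\ell,\ell]$. Then keep in $W(t)$ only the particles within distance $\ell$ of $t$. Finally replace the resulting convolution by $0$ wherever its modulus exceeds $n^\eps e^{-n\sigma}$. Call the result $\tilde\zeta(t)$. It depends only on the particles within $2\ell$ of $t$. By \eqref{local}, \eqref{Wq} and Markov's inequality with $q$ large,
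$$\|\zeta(t)-\tilde\zeta(t)\|_{L^2(\PP)}\le n^{-10}.$$

The eigenvalues of $U$ form a determinantal process whose kernel is a projection bounded by $C/\operatorname{dist}(t,t')$. Such a process is negatively associated \cite{Gh,Ly}: increasing functions of its restrictions to disjoint sets have nonpositive covariance. We use this as in \cite{PDL}. Let $X,X'$ be real functions, bounded by $1$, of the restrictions to disjoint arcs $I,I'$, and let $N_I,N_{I'}$ be the numbers of particles there. The functions $2N_I\pm X$ and $2N_{I'}\pm X'$ are increasing, so
$$|\operatorname{Cov}(X,X')|\le-4\operatorname{Cov}(N_I,N_{I'})\le\frac{C|I||I'|}{\operatorname{dist}(I,I')^2}.$$
Applying this to real and imaginary parts gives
$$|\operatorname{Cov}(\tilde\zeta(t),\tilde\zeta(t'))|\le Cn^{2\eps}e^{-2n\sigma}\min\Bigl(1,\frac{\ell^2}{\operatorname{dist}(t,t')^2}\Bigr).$$
Integrating in $t$ and $t'$, we obtain
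\begin{equation}\label{var}
\operatorname{Var}F\le Cn^{2\eps}e^{-2n\sigma}\ell+Cn^{-20}\le n^{-1-A+O(\eps)}.
\end{equation}

It remains to bound $Z$ under the Gaussian law. Shift the contour in the definition of $Z$ by $i\sigma$, and take $a_k,b_k$ with $s=\sigma$. The Gaussian Laplace transform gives
\begin{align*}
\int|Z|^2\,d\gamma_m&=e^{-2n\sigma}\Bigl\langle e^{int}\exp\sum_{k\le m}k\bigl(2a_kb_k+a_k^2e^{-ikt}+b_k^2e^{ikt}\bigr)\Bigr\rangle_t\\
&\le e^{-2n\sigma}\Bigl\langle\exp\sum_{k\le m}k\bigl((a_k+b_k)^2-b_k^2(1-\cos kt)\bigr)\Bigr\rangle_t.
\end{align*}
Put $r_1:=r^2e^{-2\sigma}$, so that $kb_k^2=r_1^k/k$. By \eqref{ab},
\begin{equation}\label{gauss}
\int|Z|^2\,d\gamma_m\le e^{-2n\sigma}n^{o(1)}\Bigl\langle\frac{1-r_1}{|1-r_1e^{it}|}\Bigr\rangle_t\le n^{-1-A+O(\eps)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:U}(2)]
Since $A<1$, we have $A<(1+3A)/4<(1+A)/2$. Take $\eps$ small. By \eqref{mean} and \eqref{var}, $F/\E F\to1$ in probability. By \eqref{FZ}, the event
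$$\{|Z|>n^{-(1+3A)/4}\}$$
then has $\nu_m$-probability tending to $1$. By \eqref{gauss}, its $\gamma_m$-probability tends to $0$. Hence $d_2(n,m)\to1$. Finally $\E F>0$, so \eqref{FZ} also shows that $\Theta_n:=(-1)^nZ/\E F$ satisfies $\Theta_n(\pp)-\det U\to0$ in probability.
\end{proof}

\end{document}
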